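# The growth of the Fomin–Kirillov algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fomin–Kirillov algebras $\mathcal E_n$ were recently shown to be infinite-dimensional for $n\ge 6$. We prove that they have infinite Gelfand–Kirillov dimension for all $n\ge6$ and exponential growth for all $n\ge7$, with growth rate $n-\ln n+O(\ln\ln n)$. The same holds for the Nichols algebras of transpositions. No computer calculation is used.

## 1. Introduction

The Fomin–Kirillov algebra $\mathcal E_n$ [FK] has generators $x_{ij}=-x_{ji}$, indexed by pairs of distinct vertices from an $n$-element set. Its relations, for distinct indices, are
$$x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0 .$$
It is a braided Hopf algebra [FP, MS], and it maps onto a Nichols algebra $\mathcal B_n$.

**Previous results.** In characteristic zero, $\mathcal E_n=\mathcal B_n$ is finite-dimensional for $n\le5$ (see [BLM]). Fomin and Kirillov's question about larger $n$ was answered in October 2026.

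- Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin [AAHLRV] proved that $\mathcal B_n$, and hence $\mathcal E_n$, is infinite-dimensional for $n\ge6$.
- Zhang [Z] found by computer a primitive element of degree 14 in $\mathcal E_6$. It generates a polynomial subalgebra and shows that $\mathcal E_n\ne\mathcal B_n$ for $n\ge 6$.

These theorems leave open how large the algebras are. To my knowledge, polynomial growth had not been excluded for any $n$.

**New results.** For a graded algebra $A=\bigoplus_k A^k$, write $H_A(t)$ for its Hilbert series and $\gamma(A)=\limsup_k(\dim A^k)^{1/k}$ for its growth rate.

**Theorem.** *Let $A_n$ be either $\mathcal E_n$ over any field, or $\mathcal B_n$ over a field of characteristic $0$ or $2$.*

**(A)** *If $n\ge6$, then $\sum_{k\le5l^2}\dim A_n^k\ge2^l$ for all $l\ge1$. Hence $\operatorname{GKdim}A_n=\infty$.*

**(B)** *If $n\ge7$, then $A_n$ has exponential growth, with $\gamma(A_n)\ge2^{1/12}$.*

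**(C)** *If $n\ge7$, then*
$$n-\ln n-\log_2\log_2n-16\ \le\ \gamma(A_n)\ \le\ n-\ln n .$$

In characteristic zero this determines the Gelfand–Kirillov dimension of every $\mathcal E_n$ and $\mathcal B_n$. It is $0$ for $n\le5$ and infinite otherwise. We do not decide whether $A_6$ has exponential or intermediate growth.

Finitely generated PI algebras have finite Gelfand–Kirillov dimension [Be]. Locally finite graded one-sided Noetherian algebras have subexponential growth [SZ]. The Theorem therefore gives:

**Corollary.** *For $n\ge6$, $A_n$ satisfies no polynomial identity. For $n\ge7$, it is neither left nor right Noetherian.*

**Method and credit.** Parts of our argument have analogues for the quantization map of Lenart and Maeno [LM, §§3, 5], which extends that of [FGP]. Their treatment has three features:

1. The quantum quadratic algebra acts on a module, and a polynomial $F$ is recovered from its value $F(X)(1)$ on a single vector.
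2. Products built one vertex at a time are decoded factor by factor, because operators of one level treat the factors of higher levels as scalars.
3. Deformed products are compared with undeformed ones through their lowest homogeneous components.

This scheme concerns the commutative subalgebra of Dunkl elements rather than the whole algebra. Its three features resemble Lemmas 2, 3 and 4.

Two ideas are borrowed. Lemma 4 is a version of the slope construction in [AAH]. Section 6 uses the case $p=2$ of the partial semisimplification of [AAHLRV], who applied it with $p=3$. The main new step is an iteration of Lemma 4 that roughly squares dimensions while only doubling degrees.

## 2. Preliminaries

See [HS] for the standard facts in this section.

A *module* over a finite group $G$ will mean a Yetter–Drinfeld module. This is a representation $M=\bigoplus_{g\in G}M_g$ with $gM_h=M_{ghg^{-1}}$. Elements of $M_g$ have *$G$-degree* $g$. The braiding is $c(x\otimes y)=gy\otimes x$ for $x\in M_g$.

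A *bialgebra* will mean a connected, locally finite, $\mathbb N$-graded bialgebra $R$ in this category. Its coproduct $\Delta$ is multiplicative for the product
$$(a\otimes b)(a'\otimes b')=a(ga')\otimes bb'\qquad(b\in R_g).$$
For a primitive element $x\in R_g$, put $\operatorname{ad}x(z)=xz-(gz)x$. Then
$$\operatorname{ad}x(zz')=\operatorname{ad}x(z)\,z'+(gz)\operatorname{ad}x(z').$$

The Nichols algebra $\mathcal B(W)$ is the quotient of $T(W)$ by the kernels of the braided symmetrizers. It depends only on the braiding, and its quadratic relations are $\ker(1+c)$. A submodule $X\subseteq W$ generates a copy of $\mathcal B(X)$. We also use two standard properties.

- **(N1)** An element of $\mathcal B(W)$ without constant term vanishes if the component of its coproduct in $\mathcal B(W)\otimes W$ vanishes.
- **(N2)** A bialgebra generated by its degree-one part $W$ maps onto $\mathcal B(W)$.

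We allow $W$ to carry a positive grading, which then grades $\mathcal B(W)$. Write $W[d]$ for $W$ placed in degree $d$. Inequalities between formal series are coefficientwise. For graded modules, possibly over different groups, write
$$W\succeq W'\quad\text{if}\quad H_{\mathcal B(W)}\ge H_{\mathcal B(W')}.$$

**Lemma 1.** *If $W$ is a graded submodule of primitive elements in a bialgebra $R$, then $H_R\ge H_{\mathcal B(W)}$.*

*Proof.* Filter the subalgebra generated by $W$ by the number of factors from $W$. This is a bialgebra filtration by graded submodules. By (N2), the associated graded bialgebra maps onto $\mathcal B(W)$. This map preserves the original degrees. ∎

Let $V_n$ be the span of the $x_{ij}$, placed in degree 1. It is a module over the symmetric group $\mathfrak S_n$, which permutes the indices; the $G$-degree of $x_{ij}$ is $s_{ij}=(i\,j)$. By definition $\mathcal B_n=\mathcal B(V_n)$. The relations of $\mathcal E_n$ lie in $\ker(1+c)$, so over any field $\mathcal E_n$ is a bialgebra mapping onto $\mathcal B_n$.

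The *support* of a word is the set of vertices occurring in it. The relations and the braiding preserve supports. Hence both algebras decompose as vector spaces according to support.

Each $\mathcal E_n^k$ is the cokernel of an integer matrix, and each $\mathcal B_n^k$ is the image of one. Therefore, for every field $\Bbbk$,
$$H_{\mathcal E_n(\Bbbk)}\ge H_{\mathcal E_n(\mathbb Q)}\ge H_{\mathcal B_n(\mathbb Q)}\ge H_{\mathcal B_n(\mathbb F_2)}.$$
Field extensions do not change these series. **It thus suffices to prove the upper bound for $\mathcal E_n$ over every field, and the lower bounds for $\mathcal B_n$ over $\mathbb F_2$.**

## 3. Evaluation and factorization

In Sections 3 and 4 the field is arbitrary. On $\mathcal E_n$ or $\mathcal B_n$, let $\partial_{ij}(f)$ be the coefficient of the right tensor factor $x_{ij}$ in $\Delta(f)$. Then $\partial_{ij}(x_{ij})=1$, the operator $\partial_{ij}$ kills the generators of all other edges, and
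$$\partial_{ij}(ff')=\partial_{ij}(f)\,s_{ij}(f')+f\,\partial_{ij}(f').$$

**Lemma 2 (evaluation).** *Fix vertices $i\ne v$. Let $F$ be a noncommutative polynomial in the $x_{ij}$ with $j\ne i,v$. In either $\mathcal E_n$ or $\mathcal B_n$, if $F(\operatorname{ad}x)(x_{iv})=0$, then $F(x)=0$.*

*Proof.* By induction on degree,
$$F(\operatorname{ad}x)(x_{iv})=F(x)x_{iv}+\sum_{j\ne i,v}f_jx_{ij}$$
for some elements $f_j$. Applying $\partial_{iv}$ gives $F(x)+\sum_j\partial_{iv}(f_j)x_{vj}$. The part of this element whose support avoids $v$ is $F(x)$. ∎

Number the vertices from $0$ and put $y_i=x_{0i}$. Define sets of words by
$$\mathcal R_0=\{1\},\qquad \mathcal R_j=\mathcal R_{j-1}\ \sqcup\ \mathcal R_{j-1}\,y_j\,\mathcal R_{j-1}.$$
Their length generating polynomials satisfy
$$\rho_0=1,\qquad \rho_j=\rho_{j-1}+t\rho_{j-1}^2.\tag{1}$$

**Lemma 3 (factorization).** *For $j<n$, the words in $\mathcal R_j$ are linearly independent in $\mathcal B_n$.*

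*Proof.* We use induction on $j$. Let $B$ be the subalgebra generated by the edges within $\{0,\dots,j-1\}$. Let $S$ be the subalgebra generated by the $x_{ij}$ with $i<j$.

By the support decomposition, it suffices to treat a relation $\sum_{w\in\mathcal R_{j-1}}b_wy_jw=0$ with each $b_w$ in the span of $\mathcal R_{j-1}$. Applying $\partial_{0j}$ gives
$$\sum_w b_wf_w=0,\qquad f_w=s_{0j}(w)\in S.$$
The $f_w$ are linearly independent by induction.

For an edge $e$ within $\{0,\dots,j-1\}$, we have $\partial_eS=0$ and $s_eS=S$. Hence
$$\partial_e(bf)=\partial_e(b)\,s_e(f)\qquad(b\in B,\ f\in S).$$
Suppose some $b_w\ne0$, and let $k$ be the largest degree occurring in any $b_w$. By (N1), there is a product $D$ of $k$ such operators $\partial_e$ for which the scalars $D(b_w)$ are not all zero. Applying $D$ gives $\sum_w D(b_w)\,g(f_w)=0$ for a single permutation $g$. This contradicts the independence of the $f_w$. ∎

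## 4. The upper bound

Let $S_m\subseteq\mathcal E_n$ be generated by $y_1,\dots,y_m$, and write $H_m$ for its Hilbert series. By symmetry, any $m$ edges at a common vertex generate a copy of $S_m$. For $i,j\ge1$, the defining relations give
$$\operatorname{ad}x_{ij}(y_i)=y_iy_j,\qquad \operatorname{ad}x_{ij}(y_j)=-y_jy_i,\qquad \operatorname{ad}x_{ij}(y_k)=0\quad(k\ne i,j).\tag{2}$$
So in any word the generators at vertex $0$ can be moved to the left, as in [FP]. Repeating this at the other vertices gives $H_{\mathcal E_n}\le H_1\cdots H_{n-1}$. It therefore suffices to prove that $H_{n-1}$ converges at $t=1/(n-\ln n)$.

Fix $m\le n-2$, put $y=y_{m+1}$, and consider the graded subspace
$$J=\{w\in S_m:\ ywy\in S_myS_m\}.$$
It contains $1$. It contains $y_1,\dots,y_m$, since applying $\operatorname{ad}x_{i,m+1}$ to $y_i^2=0$ gives $y_iyy_i+yy_iy=0$. By (2), it is stable under $\operatorname{ad}x_{ij}$ for $1\le i,j\le m$.

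Thus for each $i\in\{1,\dots,m\}$, the space $J$ contains $F(\operatorname{ad}x)(y_i)$ for every polynomial $F$ in the $m-1$ generators $x_{ij}$ with $1\le j\le m$. The $G$-degrees occurring in these elements send $i$ to $0$. So different values of $i$ contribute independent subspaces, and Lemma 2 yields
$$H_J\ge1+mtH_{m-1},\tag{3}$$
where the last term is absent if $m=0$.

Let $J'$ be a graded complement of $J$ in $S_m$. By induction on the number of letters $y$, the algebra $S_{m+1}$ is spanned by $S_m$ and the spaces $S_m\,y\,(J'y)^r\,S_m$ with $r\ge0$. Hence
$$H_{m+1}\le H_m+tH_m^2\sum_{r\ge0}t^r(H_m-H_J)^r.\tag{4}$$

Now fix $t>0$. Put $a_m=1/(tH_m(t))$, with $a_m=0$ if the series diverges. This sequence is nonincreasing, and $a_0=1/t$. If $a_m>0$, then
$$a_m-a_{m+1}\le\frac1{1+tH_J(t)}\le1 .$$
Indeed, the first inequality is trivial when $a_m\le1/(1+tH_J(t))$. Otherwise the geometric series in (4) converges, and summing it gives the inequality.

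It follows that $a_{m-1}\le a_m+1$ and $mt\ge1-ta_m$. By (3),
$$tH_J(t)\ge t+\frac{1-ta_m}{a_m+1}\ge\frac1{a_m+1}.$$
Put $\Psi(a)=a+\ln(1+a/2)$. On $[a_{m+1},a_m]$ its derivative is at most $1+1/(a_m+1)$. Hence $\Psi(a_m)-\Psi(a_{m+1})\le1$. This also holds when $a_m=0$. So if $H_{n-1}(t)$ diverges, then $\Psi(1/t)\le n-1$.

On the other hand, $\ln n\le1+n/4$ gives $1+(n-\ln n)/2>3n/8>n/e$. Thus $\Psi(n-\ln n)>n-1$, and $H_{n-1}$ converges at $t=1/(n-\ln n)$. This proves the upper bound in (C).

## 5. The lowest component of the coproduct

**From now on the field is $\mathbb F=\mathbb F_2$.**

For graded modules $X$ and $Y$, put $R=\mathcal B(X\oplus Y)$ and
$$L_k(X,Y)=(\operatorname{ad}X)^k(Y)\subseteq R.$$
This is a graded submodule. Let $\theta(z)$ be the component of $\Delta(z)$ in $\mathcal B(X)\otimes Y$.

**Lemma 4.** *Let $k\ge1$.*

(a) *The map $\theta$ is injective on $L_k(X,Y)$. Moreover $\theta(\operatorname{ad}x(z))=x*\theta(z)$, where for $x\in X_g$ and $y\in Y_h$,*
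$$x*(f\otimes y)=xf\otimes y+(gf)(ghg^{-1}x)\otimes gy .\tag{5}$$
*In particular, $L_1(X,Y)\cong(1+c^2)(X\otimes Y)$, and $L_k(X,Y)$ is additive in $Y$.*

(b) $X\oplus Y\succeq L_k(X,Y)$.

*Proof.* We first show that every $z\in L_k(X,Y)$ satisfies
$$\Delta(z)\in z\otimes1+\mathcal B(X)\otimes R.\tag{6}$$
This holds for $k=0$. The space $\mathcal B(X)\otimes R$ is stable under left and right multiplication by $\Delta(x)$. Also
$$\Delta(x)(z\otimes1)-(gz\otimes1)\Delta(x)=\operatorname{ad}x(z)\otimes1,$$
because the two terms $gz\otimes x$ cancel. So (6) follows by induction.

By (6), $\theta(z)$ is the whole component of $\Delta(z)$ in $R\otimes(X\oplus Y)$. Injectivity follows from (N1). Formula (5) is the expansion of
$$\theta(\operatorname{ad}x(z))=(x\otimes1)\theta(z)-\theta(gz)(x\otimes1).$$

For (b), give $X$ weight $1$ and $Y$ weight $-k$. Grade the algebra $R\otimes R$ by the weight of the left factor. By (6), for $z\in L_k(X,Y)$ all components of $\Delta(z)$ have nonnegative weight, and the component of weight zero is $z\otimes1+1\otimes z$.

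Let $A$ be the subalgebra generated by $L_k(X,Y)$, and let $\Delta_0$ be the weight-zero component of $\Delta|_A$. Since no negative weights occur, $\Delta_0$ is multiplicative. The generators of $A$ are primitive for $\Delta_0$. Hence $\Delta_0(A)\subseteq A\otimes A$, and coassociativity and the counit axiom hold because they hold on generators. Now apply Lemma 1 to the bialgebra $(A,\Delta_0)$. ∎

## 6. Primitive elements from an involution

Lemma 4 needs a decomposable module, whereas $V_n$ is simple. We obtain decomposable modules by the construction of [AAHLRV], which is elementary in characteristic 2.

Fix an involution $\sigma\in G$. For a module $M$, put
$$\mathsf TM=\ker(1+\sigma)/\operatorname{im}(1+\sigma).$$
Every representation of $\langle\sigma\rangle$ is a sum of trivial and free ones, and $\mathsf T$ kills the free ones. A tensor product with a free factor is free. So the natural map $\mathsf TM\otimes\mathsf TN\to\mathsf T(M\otimes N)$ is an isomorphism.

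If $g$ does not commute with $\sigma$, then $M_g\oplus M_{\sigma g\sigma}$ is free. Hence $\mathsf TM$ is a module over the centralizer $C_G(\sigma)$. Checking on invariant $G$-homogeneous representatives shows that $\mathsf T$ preserves braidings.

Consequently, for a bialgebra $R$, the space $\mathsf TR$ is a bialgebra with $H_R\ge H_{\mathsf TR}$. An invariant element $r$ has primitive class if its reduced coproduct $\Delta(r)-r\otimes1-1\otimes r$ lies in the image of $1+\sigma$.

For a conjugation-stable set $\mathcal O\subseteq G$, let $\mathbb F\mathcal O$ be the module with basis $\mathcal O$, the evident $G$-grading, and the conjugation action. We need two particular modules.

- $K=\mathbb F\{v_2,v_3,v_4\}$ over $\mathfrak S_4$, where $v_2=(12)(34)$, $v_3=(13)(24)$ and $v_4=(14)(23)$.
- $U_m$ over $\mathfrak S_m$: the permutation representation, with basis $(u_k)$ and trivial $G$-degree.

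**Proposition 5.**

(a) $V_{m+2r}\succeq V_m\oplus U_m[3]^{\oplus r}$.

(b) $V_6\succeq V_4[2]\oplus K[1]$ *and* $V_7\succeq V_4[2]\oplus K[1]\oplus K[3]$.

*Proof.* Let $\sigma\in\mathfrak S_n$ be an involution, and write $i'=\sigma(i)$. Consider three kinds of elements of $\mathcal B_n$:

1. generators fixed by $\sigma$;
2. products $x_{ij}x_{i'j'}$, where $i,i',j,j'$ are distinct;
3. elements $u_{ii',k}=x_{ik}x_{i'k}x_{ik}$, where $i\ne i'$ and $k=k'$.

We claim that each is nonzero, is $\sigma$-invariant, and has primitive class in $\mathsf T\mathcal B_n$. We also claim that each spans its component for the decomposition by degree, $G$-degree and support.

This is clear for the first kind. For the second, the two factors commute, and the reduced coproduct is $(1+\sigma)(x_{ij}\otimes x_{i'j'})\ne0$.

For the third kind, put $a=x_{ik}$, $b=x_{i'k}$ and $d=x_{ii'}$. The words of length 3 in these letters with $G$-degree $(i\,i')$ and no equal adjacent letters are $aba$, $bab$, $adb$ and $bda$. The relations
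$$ab+bd+da=0,\qquad ba+db+ad=0,\qquad a^2=b^2=0$$
show that all four are equal. They are nonzero by Lemma 3, since $y_1y_2y_1\in\mathcal R_2$. In the subbialgebra generated by $a,b,d$, the degree-two part has only the two 3-cycles as $G$-degrees, so it is free over $\langle\sigma\rangle$. The reduced coproduct of $aba$ is therefore an invariant element of a free representation, and so lies in the image of $1+\sigma$.

This proves the claims. Since $\sigma$ permutes the components, distinct elements on our list have linearly independent classes in $\mathsf T\mathcal B_n$. We now apply Lemma 1 to $\mathsf T\mathcal B_n$.

For (a), let $\sigma$ have $r$ two-cycles and $m$ fixed points. Take the generators joining fixed points, together with all the $u_{ii',k}$. Each transposition $(i\,i')$ acts trivially on these elements. So their span has the braiding of $V_m\oplus U_m[3]^{\oplus r}$.

For (b), take $\sigma=(1\,1')(2\,2')(3\,3')$. Its centralizer is the symmetry group of the cube. The central element $\sigma=-1$ acts trivially, so the braiding can be computed over the quotient $\mathfrak S_4$.

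The six elements $(i\,j)(i'\,j')$ map bijectively to the transpositions of $\mathfrak S_4$. The three elements $(i\,i')$ map bijectively to the double transpositions. Hence the elements of the second kind span $V_4[2]$, and the $x_{ii'}$ span $K[1]$. When $n=7$, the elements of the third kind span $K[3]$. ∎

## 7. Six and seven vertices

Since $\mathcal B_n\subseteq\mathcal B_{n+1}$, it suffices to prove (A) for $n=6$ and (B) for $n=7$.

### 7.1. Reduction to the alternating group of degree four

In $\mathcal B(V_4)\otimes K$, formula (5) gives
$$x_{12}*(1\otimes v_3)=x_{12}\otimes v_3+x_{34}\otimes v_4.$$
Apply $x_{23}*$ and use $x_{23}x_{34}+x_{24}x_{23}=x_{34}x_{24}$. The result is
$$x_{13}x_{14}\otimes v_2+x_{23}x_{12}\otimes v_3+x_{34}x_{24}\otimes v_4 .$$
This element is nonzero by Lemma 3. Its $G$-degree is $(1\,2\,4)$. It is fixed by $(1\,2\,4)$, which generates its own centralizer. So $L_2(V_4,K)$ contains a copy of $\mathbb F\{\text{3-cycles of }\mathfrak S_4\}$.

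Over the alternating group $\mathfrak A_4$, this module is a sum $P\oplus Q$, with one summand for each class of 3-cycles. Proposition 5 and Lemma 4 give
$$V_6\succeq(P\oplus Q)[5],\qquad V_7\succeq(P\oplus Q)[5]\oplus(P\oplus Q)[7].\tag{7}$$

Identify $\mathfrak A_4$ with the affine group of $\mathbb F_4=\{0,1,\omega,\omega^2\}$. Let $\pi_b(x)=\omega x+\omega^2b$, a 3-cycle fixing $b$. Then $P$ and $Q$ have bases $(p_b)$ and $(q_b)$, indexed by $b\in\mathbb F_4$, of $G$-degrees $\pi_b$ and $\pi_b^{-1}$. The group acts on the indices, and (5) becomes
$$p_e*(f\otimes q_b)=p_ef\otimes q_b+(\pi_ef)\,p_{e+\tau}\otimes q_{b+\tau},\qquad \tau=\omega^2(e+b).\tag{8}$$
Note that $\pi_e\pi_b^{-1}$ is translation by $\tau$.

### 7.2. Proof of (B)

Let $E=(\mathbb F_4,+)$ be the translation subgroup. For $0\ne\tau\in E$, let $Z_\tau$ be the permutation representation on $E/\langle\tau\rangle$, placed in $G$-degree $\tau$. Put $Z=\bigoplus_{\tau\ne0}Z_\tau$.

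By (8), $\theta L_1(P,Q)$ is spanned by the six elements $p_e\otimes q_b+p_{e+\tau}\otimes q_{b+\tau}$ with $e\ne b$. Hence $L_1(P,Q)\cong Z$ as a module over $E$.

On $Z_\tau\otimes Z_{\tau'}$, the map $c^2$ is the action of $\tau+\tau'$. If $\tau=\tau'$, this is the identity. If $\tau\ne\tau'$, the tensor product is the regular representation of $E$, and the image of $1+c^2$ is $Z_{\tau+\tau'}$. Therefore
$$L_1(Z,Z)\cong Z\oplus Z.$$

For a polynomial $f=\sum f_dt^d$ with nonnegative integer coefficients, write $Z(f)=\bigoplus_dZ[d]^{\oplus f_d}$. Lemma 4 gives
$$Z(f+g)\succeq Z(2fg).\tag{9}$$
By (7) and Lemma 4,
$$V_7\succeq Z\big((t^5+t^7)^2\big)=Z\big((t^{10}+t^{12})+(t^{12}+t^{14})\big).$$
Put $\varphi=t^{11}+t^{13}$. Repeated use of (9) yields
$$V_7\succeq Z(2\varphi^2)\succeq Z(2\varphi^4)\succeq Z(2\varphi^8)\succeq\cdots .$$
In particular $H_{\mathcal B_7}\ge\varphi^{2^i}$ for all $i\ge1$. At $t=2^{-1/12}$ we have $\varphi(t)>2t^{12}=1$. So $H_{\mathcal B_7}$ diverges there, and $\gamma(\mathcal B_7)\ge2^{1/12}$. ∎

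### 7.3. Proof of (A)

We use one result from the reflection theory of Nichols algebras, which is valid over any field ([AHS]; [HS, Chapters 13–14]).

Let $(M_1,M_2)$ be a pair of finite-dimensional simple modules. If $L_d(M_1,M_2)\ne0=L_{d+1}(M_1,M_2)$, the first reflection of the pair is $(M_1^*,L_d(M_1,M_2))$. The second reflection is defined symmetrically.

> **Reflection theorem.** Suppose that all iterated reflections of $(M_1,M_2)$ are defined, always with $d=2$. Then $\mathcal B(M_1\oplus M_2)$ contains nonzero submodules $N_j$ of bidegree $(j+1,j)$, for $j\ge0$, with the following property. For every $l$, multiplication in a suitable order is injective on the tensor product of the subalgebras generated by $N_0,\dots,N_{l-1}$.

This is the tensor decomposition along a reduced word [HS, §14.1], applied to $s_1s_2s_1\cdots$ in type $A_1^{(1)}$.

**Lemma 6.** $L_2(P,Q)\cong P$ *and* $L_3(P,Q)=0$.

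*Proof.* Write $2$ and $3$ for the indices $\omega$ and $\omega^2$. Then
$$\pi_0=(1\,2\,3),\quad\pi_1=(0\,3\,2),\quad\pi_2=(0\,1\,3),\quad\pi_3=(0\,2\,1).$$
Sums over orbits of $c$ lie in $\ker(1+c)$. So in $\mathcal B(P)$ we have
$$p_b^2=0,\qquad p_0p_2+p_3p_0+p_2p_3=0,\qquad p_1p_0+p_3p_1+p_0p_3=0.$$
These relations imply
$$p_3p_2p_3=p_3p_0p_2=p_2p_3p_2,\qquad p_0p_2p_3=p_3p_0p_3=p_3p_1p_0.\tag{10}$$

The space $\theta L_1(P,Q)$ is spanned by the orbit of $z=p_2\otimes q_0+p_3\otimes q_1$. Translation by $1$ fixes $z$, so to find $L_2$ we need only apply $p_0$ and $p_2$. By (8),
$$p_2*z=p_2^2\otimes q_0+p_2p_3\otimes q_1+p_2p_3\otimes q_1+p_0^2\otimes q_3=0,$$
$$w:=p_0*z=p_2p_3\otimes q_0+p_0p_3\otimes q_1+p_1p_3\otimes q_2 .$$
We have $w\ne0$, because $c$ does not fix $p_2\otimes p_3$. The element $w$ has $G$-degree $\pi_3$ and is fixed by $\pi_3$. Hence its orbit spans a copy of $P$.

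To find $L_3$, it suffices by $\pi_3$-invariance to apply $p_3$ and $p_0$ to $w$.

The element $p_3*w$ is $\pi_3$-invariant and involves only $q_0,q_1,q_2$. Its $q_0$-coefficient is $p_3p_2p_3+p_2p_3p_2$, which vanishes by (10). So $p_3*w=0$.

In $p_0*w$, two terms contain a square, and two terms $p_0p_1p_3\otimes q_2$ cancel. What remains is $(p_0p_2p_3+p_3p_1p_0)\otimes q_0$, which vanishes by (10). ∎

The modules $P$ and $Q$ are simple and dual to each other. Conjugation by an odd permutation interchanges them, so Lemma 6 also holds with their roles reversed. Hence each reflection interchanges the pairs $(P,Q)$ and $(Q,P)$, with $d=2$.

The reflection theorem and (7) now give
$$H_{\mathcal B_6}(t)\ge\prod_{j=0}^{l-1}\big(1+t^{5(2j+1)}\big).$$
The right side has degree $5l^2$, and its coefficients sum to $2^l$. This proves (A). ∎

## 8. The lower bound for the growth rate

The squaring argument has a general form.

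**Lemma 7.** *Let $m\ge5$. Let $M$ be a finite-dimensional module over $\mathfrak S_m$, concentrated in degree $D$, with no component of trivial $G$-degree. Then*
$$\dim M\le2m^4\,\gamma\big(\mathcal B(M^{\oplus4})\big)^D.$$

*Proof.* Let $g,h\ne1$. We first show that a proportion at least $m^{-4}$ of the conjugates of $h$ do not commute with $g$.

Choose $i$ with $j:=g(i)\ne i$, and choose $k\notin\{i,j\}$. Choose $\alpha$ with $h\alpha\ne\alpha$, and $\beta\notin\{\alpha,h\alpha,h^{-1}\alpha\}$. Consider the permutations $\pi$ sending $\alpha,h\alpha,\beta$ to $i,k,j$ respectively. If $h\beta\ne\beta$, also require $\pi(h\beta)=l$ for a fixed $l\notin\{i,j,k,g(k)\}$.

At most four values are prescribed, so these $\pi$ form a proportion at least $m^{-4}$ of $\mathfrak S_m$. For $h'=\pi h\pi^{-1}$ we have $gh'(i)=g(k)$, whereas $h'g(i)$ is $j$ or $l$. Thus $gh'\ne h'g$.

Since $\dim M_h$ is constant on conjugacy classes, the submodule
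$$N=\bigoplus_{gh\ne hg}M_g\otimes M_h$$
has dimension at least $m^{-4}(\dim M)^2$. The map $c^2$ permutes these summands and fixes none, since it replaces $h$ by $ghg^{-1}$. A fixed vector of $c^2$ is determined by its components in one summand from each orbit. So $M'=(1+c^2)N$ satisfies
$$\dim M'\ge\tfrac12\dim N\ge\varepsilon(\dim M)^2,\qquad\varepsilon=\frac1{2m^4}.$$

The module $M'$ lies in degree $2D$ and again has no component of trivial $G$-degree. Lemma 4 with $X=Y=M^{\oplus2}$ gives $M^{\oplus4}\succeq M'^{\oplus4}$. Iterating, the component of $\mathcal B(M^{\oplus4})$ of degree $2^iD$ has dimension at least $(\varepsilon\dim M)^{2^i}$ for every $i$. The lemma follows. ∎

We now prove the lower bound in (C). It is trivial for $n\le12$, so assume $n\ge13$. Put $m=n-8$, $j=n-10$ and $\gamma=\gamma(\mathcal B_n)$. By Section 4, $\gamma+1\le n$.

Label the $m$ vertices of $V_m$ by $0,1,\dots,j,v$. For a word $w\in\mathcal R_j$ of length $k$, consider
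$$z_w=w(\operatorname{ad}x)\big(\operatorname{ad}x_{0v}(u_v)\big)\in L_{k+1}(V_m,U_m[3]).$$
It has degree $k+4$, and its $G$-degree moves $v$. By (5), the coefficient of $u_v$ in $\theta(z_w)$ is $w(\operatorname{ad}x)(x_{0v})$. Lemmas 2 and 3 therefore show that the $z_w$ are linearly independent.

Let $M$ be the sum of the components of $L_{k+1}(V_m,U_m[3])$ of nontrivial $G$-degree. Proposition 5(a) with $r=4$ and Lemma 4 give $V_n\succeq M^{\oplus4}$. By Lemma 7,
$$[t^k]\rho_j\le2n^4\gamma^{k+4}\qquad\text{for all }k.$$

Set $t=1/(\gamma+1)$ and $b_i=1/(t\rho_i(t))$. Summing the last inequality against $t^k$ gives
$$b_j\ge\frac1{2n^4\gamma^4}\ge\frac1{2n^8}.\tag{11}$$
By (1), we have $b_0=\gamma+1$ and $b_{i+1}=b_i^2/(b_i+1)$. For $\Phi(b)=b+\ln b$, it follows that
$$\Phi(b_i)-\Phi(b_{i+1})=\frac{b_i}{b_i+1}+\ln\Big(1+\frac1{b_i}\Big)\ge1.$$

Let $i_0=\lceil\Phi(b_0)\rceil$, so that $i_0\le\gamma+\ln n+2$. Then $b_{i_0-1}\le1$, and hence $b_{i_0}\le\frac12$. Since $b_{i+1}\le b_i^2$, we get $b_{i_0+s}\le2^{-2^s}$ for all $s\ge0$. Comparing with (11),
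$$n-10=j\le i_0+\log_2\log_2(2n^8)\le\gamma+\ln n+\log_2\log_2n+6.$$
This is the lower bound in (C), and the Theorem is proved. ∎
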